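\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\arsinh}{\operatorname{arsinh}}
\renewcommand{\Re}{\operatorname{Re}}
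\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Hyperbolic problems at corners and conical points]
{Hyperbolic boundary value problems\\ at corners and conical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Kreiss's theory of hyperbolic boundary value problems to polygons and to manifolds with conical points, for first-order systems whose spatial part is elliptic. Neither symmetry nor dissipativity is required. We prove well-posedness, with finite loss of derivatives, under a Lopatinskii condition at the vertices that involves only one elliptic problem on the tangent cone. For constant coefficients in a polygon we obtain a necessary and sufficient condition for every choice of domain at the corners. Time-dependent coefficients are treated as well. The proof uses complex scaling through an angle that depends on the Mellin frequency.
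\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The main result}

Let $X$ be a compact $C^\infty$--manifold with corners, with $\partial X=Y\cup Z$. The face $Y$ represents the blown-up vertices and may be disconnected. It has a collar $[0,1)\times Y$, with coordinates $(t,y)$, in which the lateral boundary $Z$ equals $[0,1)\times\partial Y$. Away from $Y$ the boundary is smooth, and $Z$ may be empty. The basic example is a plane polygon with polar coordinates at each corner. We extend $t$ smoothly to $X$, with $t\ge1$ outside the collar.

Let $E$ be a Hermitian bundle over $X$ and $F$ a subbundle of $E|_Z$. Over the collar, we identify both with pullbacks from $t=0$. Writing $\tau$ for time, we study the problem
\begin{equation}\label{prob}
 Lu:=\partial_\tau u+Au=f,\qquad u|_Z\in F,\qquad A=t^{-1}P .
\end{equation}
Here $P$ is a first-order differential operator on $X$ with coefficients smooth on $\R\times X$, and in the collar
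\[
 P=a(\tau,t,y)\,t\partial_t+b(\tau,t,y,\partial_y).
\]
With $s=\log t$ we have $t\partial_t=\partial_s$. We assume the following pointwise conditions on the principal symbol, taken in the variables $(\tau,s,y)$ in the collar, at all points including those with $t=0$.
\begin{itemize}
\item[(E)] $P$ is elliptic, and $F$ satisfies the Shapiro--Lopatinskii condition.
\item[(H)] Either $\partial_\tau+P$ is hyperbolic with semisimple characteristic roots of constant multiplicity and $F$ satisfies the uniform Kreiss--Lopatinskii condition, or $\partial_\tau+P$ is symmetric hyperbolic for some smooth metric on $E$ and $F$ is maximal dissipative.
\end{itemize}
Condition (H) is the classical hypothesis for well-posedness away from the vertices, see \cite{Kre,Met,BS}. The question is what must be added at the vertices.

Suppose first that $P$ is independent of $\tau$. Let $L^2$ refer to a positive density equal to $ds\,dy$ in the collar, and let $H^1_F$ consist of the $u$ with $u|_Z\in F$ that belong to $H^1$ in the variables $(s,y)$. The basic space is $H=t^{-1}L^2$, which for a polygon is the usual Lebesgue space. Other weights are covered by conjugating $A$ with a power of $t$; this preserves (E) and (H).

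Freezing the coefficients of $P$ at $t=0$ gives an operator $P_0$ on the cone $Y^\wedge=\R_+\times Y$. A number $z$ is an \emph{indicial root} if $P_0$ annihilates some $t^z\phi(y)\ne0$ satisfying the boundary condition. Throughout, we assume that \emph{no indicial root lies on the imaginary axis}, which excludes a discrete set of weights. Let $\cE$ be the finite-dimensional space of all
\[
 \Phi=\sum_{-1<\Re z<0}\ \sum_j t^z\log^jt\;\phi_{z,j}(y)
\]
that satisfy $P_0\Phi=0$ and the boundary condition. If $u=v+\omega\Phi$, where $v\in H^1_F$ and $\omega$ is a cut-off function, we call $\Phi$ the \emph{singular part} of $u$. A \emph{vertex condition} is a subspace $\cS\subset\cE$. It defines the domain
\[
 \cD=H^1_F(X)\oplus\omega\,\cS .
\]
These are the domains of the closed extensions of $A$ in $H$. Each embeds compactly in $H$, and $A\colon\cD\to H$ is Fredholm \cite{Kon,GM,Kra}.

For $Z=\emptyset$, the Green's formula of \textsc{Gil--Mendoza} \cite{GM} and \textsc{Witt} \cite{Wit} computes the flux through the vertices in terms of singular parts. When $A$ is symmetric, it singles out the dissipative vertex conditions, and these give well-posed problems. In general there is no such argument: the energy estimates that come from (H) allow growth at the rate $C/t$.

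\begin{definition}
Problem \eqref{prob} is \emph{well posed} in $\cD$ if, for each $\tau_0\in\R$ and each $f\in C^\infty(\R;H)$ vanishing for $\tau\le\tau_0$, it has a unique solution $u\in C^\infty(\R;\cD)$ vanishing for $\tau\le\tau_0$.
\end{definition}

In that case $u|_{\tau\le T}$ depends only on $f|_{\tau\le T}$. By the open mapping theorem, the loss of derivatives is finite: for each $T>\tau_0$ there are $C$ and $N$ with
\begin{equation}\label{loss}
 \sup_{\tau\le T}\|u\|_{\cD}\le C\sum_{j\le N}\sup_{\tau\le T}\|\partial_\tau^jf\|_H .
\end{equation}

Put $W=\{v\in H^1_F(Y^\wedge)\mid tv\in L^2\}$. A \emph{mode} is a solution of the elliptic problem
\[
 (P_0+t)\,U=0,\qquad U\in W\oplus\omega\,\cE .
\]
It generates the solutions $e^{\lambda\tau}U(\lambda t,y)$, $\lambda>0$, of the frozen equation, which grow arbitrarily fast. Let $\cK\subset\cE$ be the space of singular parts of modes. For $\Re\lambda>0$, the formula $(\kappa_\lambda\Phi)(t,y)=\Phi(\lambda t,y)$, with principal branches, defines an automorphism of $\cE$. Fix a Hermitian norm on $\cE$ and set
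\[
 \Delta(\lambda)=\min\bigl\{\dist(\Phi,\cK)\bigm|\Phi\in\kappa_\lambda^{-1}\cS,\ |\Phi|=1\bigr\},
\]
with $\Delta=1$ if $\cS=0$. This function takes the place of the Lopatinskii determinant. A \emph{logarithmic region} is a set $\Lambda_C=\{\lambda\mid\Re\lambda\ge C\log(2+|\lambda|)\}$ with $C$ large.

\begin{theorem}\label{main}
Let $P$ be independent of $\tau$ and satisfy \textup{(E)} and \textup{(H)}. Consider the conditions
\begin{itemize}
\item[(i)] $A\colon\cD\to H$ has index zero,
\item[(ii)] no non-zero mode belongs to $W$.
\end{itemize}

\textup{(a)} If \textup{(i)} and \textup{(ii)} hold and $\Delta$ has a positive lower bound on some logarithmic region, then \eqref{prob} is well posed in $\cD$.

\textup{(b)} Let $P=P_0$ near $Y$. Then \eqref{prob} is well posed in $\cD$ if and only if \textup{(i)} and \textup{(ii)} hold and, for some $M$, $\Delta(\lambda)\ge|\lambda|^{-M}$ on some logarithmic region.

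In both cases, $N$ in \eqref{loss} grows at most linearly with $T-\tau_0$.
\end{theorem}

If $\cS$ is invariant under dilations, for instance if $\cS=0$, then $\Delta$ is constant, and it is positive exactly when $\cS\cap\cK=0$. Hence:

\begin{corollary}\label{cor}
Let $\cS$ be invariant under dilations. If $A\colon\cD\to H$ has index zero and no non-zero mode has its singular part in $\cS$, then \eqref{prob} is well posed in $\cD$. For $A=A_1\partial_{x_1}+A_2\partial_{x_2}$ with constant coefficients in a polygon, and a constant boundary condition on each side, these two conditions are also necessary.
\end{corollary}

When $P$ depends on time, we write $P_0(\tau)$ for the operator frozen at $(\tau,0)$.

\begin{theorem}\label{main2}
Let $P$ satisfy \textup{(E)} and \textup{(H)}. Suppose that, for each $\tau$, $P_0(\tau)$ has no indicial root on the imaginary axis and $P_0(\tau)+t\colon W\to L^2$ is bijective. Then \eqref{prob} is well posed in $H^1_F(X)$.
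\end{theorem}

\begin{remark}
(a) No hypothesis is made on the rays, on their amplification by reflections, or on the operator $P_0+\lambda t$ for non-real $\lambda$.

(b) The linear growth of $N$ cannot be improved, see Section~\ref{ex1}. We do not determine the best $N$ for a given problem.

(c) Our method needs (E), and it needs the vertices to be isolated. Edges and systems with non-elliptic spatial part are not treated.
\end{remark}

\subsection{Description of the content}

Section~\ref{sec2} collects the classical estimates and studies the frozen operator. Sections~\ref{sec3} and~\ref{sec4} contain the main argument, whose idea is as follows. After the Laplace transform, the frozen operator is $P_0+\lambda t$, and the difficulty arises when $\theta=\arg\lambda$ is close to $\pm\pi/2$. The rotation $t\mapsto e^{-i\theta}t$ makes $\lambda$ positive. But it is the Mellin multiplier $e^{\theta\sigma}$, and so it requires analytic data and coefficients. We rotate through the full angle only for $|\sigma|\ll K$, and through an angle of size $K/|\sigma|$ for $|\sigma|\gg K$, where $K$ is a large constant. This multiplier has polynomial growth. At low Mellin frequencies the hypothesis on modes applies. At high frequencies the remaining rotation, together with (E), gains a factor $K$ over the error terms of the classical estimate.

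Theorems~\ref{main} and~\ref{main2} are proved in Sections~\ref{sec5} and~\ref{sec6}, and Section~\ref{sec7} gives two examples. Appendix~\ref{appA} recalls how well-posedness is read off from the resolvent.

We turn to earlier work. The corner problem was taken up by \textsc{Osher} \cite{Os1,Os2} shortly after the work of \textsc{Kreiss} \cite{Kre}. For constant coefficients, he obtained energy estimates from a further condition, which asks for the uniform invertibility of a non-local operator coupling the two sides, and he observed that extra conditions at the corner may be needed. \textsc{Osher} \cite{Os3} and \textsc{Sarason--Smoller} \cite{SS} showed that the Kreiss condition on each side does not give well-posedness in $L^2$. See \textsc{Benoit} \cite{Ben} for an overview, and \textsc{Fang--Xiang--Xiao} \cite{FXX} for a recent comment on the lack of a general theory. \textsc{Eskin} \cite{Esk} treated the wave equation in a wedge. For symmetric systems, see \textsc{Huang--Temam} \cite{HT} and the non-uniqueness example of \textsc{M\'etivier--Rauch} \cite{MR}.

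The work closest to ours is that of \textsc{Hintz} \cite{Hi1,Hi2}, which builds on \textsc{Melrose--Wunsch} \cite{MW}. He treats non-symmetric wave operators whose principal part comes from a conic Lorentzian metric, with no lateral boundary and with the domain fixed by a weight. He assumes invertibility of the model operator on a closed half-plane of frequencies, including the oscillatory ones, and he obtains much more precise regularity than we do.

Several ingredients are borrowed. The comparison of $\kappa_\lambda^{-1}\cS$ with $\cK$ is due to \textsc{Gil--Krainer--Mendoza} \cite{GKM}, who used it in sectors of parameter-ellipticity. Complex scaling goes back to \textsc{Aguilar--Combes} \cite{AC}, and the use of the dilation generator as a monotone quantity is familiar from \textsc{Mourre} \cite{Mou}. Our multiplier plays the role of the variable orders in \cite{Hi1,Hi2}.

\subsection{Notation}\label{nota}

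$\bullet$\enspace $\|\cdot\|$ is the $L^2$--norm, so that $\|u\|_H=\|tu\|$. For $\mu\in\C$, we put
\[
 \|v\|_\mu=\|v\|_{H^1}+|\mu|\,\|tv\|.
\]
The norm $\|v\|_W$ is the case $\mu=1$.

$\bullet$\enspace $D=-i\partial_s$, and $\hat v(\sigma)$ is the unitary Fourier transform in $s$, that is, the Mellin transform in $t$. For $v\in W$, the function $\hat v$ is holomorphic in $0<\Im\sigma<1$, with boundary value $\hat v(\sigma+i)=\widehat{tv}(\sigma)$. Let $\psi$ be a scalar function that is bounded and holomorphic near the closure of this strip. Since $F$ is independent of $s$, $\psi(D)$ preserves $W$. It commutes with $P_0$, and
\begin{equation}\label{shift}
 t\,\psi(D)v=\psi(D+i)(tv).
\end{equation}

$\bullet$\enspace $\chi\in C_c^\infty(-2,2)$ is fixed, with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. We take $\omega(t)=\chi(4t)$.

$\bullet$\enspace Two cases are treated together. In the \emph{stationary case}, neither $P$ nor the functions depend on $\tau$, and $\partial_\tau$ is read as $0$. In the \emph{time-dependent case}, the functions belong to $H^1(\R_\tau;W)$ and all norms include integration in $\tau$.

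\section{Localization and the frozen operator}\label{sec2}

\subsection{The classical estimates}

Fix $\tau_0$, and let $P_0=P_0(\tau_0)$. For $0<\eps<1/4$, let $P^\eps$ be the operator on $Y^\wedge$ whose coefficients at $(\tau,t)$ are those of $P$ at the point
\[
 (\tau_0,0)+\chi\bigl((\tau-\tau_0)/\eps\bigr)\,\chi(t/\eps)\,(\tau-\tau_0,t).
\]
In the stationary case the first factor $\chi$ is omitted. Then $P^\eps=P$ for $t\le\eps$, $|\tau-\tau_0|\le\eps$, and $P^\eps$ satisfies (E) and (H) uniformly. The difference $Q=P^\eps-P_0$ is a finite sum of terms $cV$, where $V$ is $1$, $\partial_s$, or a covariant derivative on $Y$. Uniformly in $(\tau,y)$,
\begin{equation}\label{coef}
 |c|\le C\eps,\qquad \int_\R|\partial_s^jc|\,ds\le C_j\,\eps\quad(j\ge1).
\end{equation}
All derivatives of $c$ with respect to $t\partial_\tau$, $\partial_s$, $\partial_y$ are bounded uniformly in $\eps$. For fixed $\eps$, all derivatives with respect to $\partial_\tau$, $\partial_s$ are bounded. In the stationary case we also have $|\partial_s^jc|\le C_j\,t$ for $j\ge0$. We write
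\[
 \cL_\mu=P^\eps+t(\partial_\tau+\mu).
\]

\begin{lemma}\label{classical}
There is a constant $C$, independent of $\eps$, such that for $\Re\mu>0$
\begin{align}
 \|v\|_{H^1}&\le C\bigl(\|P^\eps v\|+\|v\|\bigr),\label{ell}\\
 \Re\mu\,\|tv\|&\le C\bigl(\|\cL_\mu v\|+\|v\|\bigr).\label{hyp}
\end{align}
If $\|t\partial_\tau v\|\le|\mu|\,\|tv\|$, then also
\begin{equation}\label{both}
 \cos(\arg\mu)\,\|v\|_\mu\le C\bigl(\|\cL_\mu v\|+\|v\|\bigr).
\end{equation}
The same estimates hold for $P_0$ and, in the stationary case, for $P$ on $X$.
\end{lemma}

\begin{proof}
Suppose that $v$ is supported in a shell $|s-\log R|\le1$. Then \eqref{ell} is the standard elliptic estimate. With $\tau=R\tau'$, the operator $\cL_\mu$ becomes $P^\eps+(t/R)(\partial_{\tau'}+R\mu)$. Its coefficients are bounded in $C^\infty$ in the variables $(\tau',s,y)$, uniformly in $R$ and $\eps$. The basic $L^2$--estimate under (H) (see \cite{Kre,Met} and \cite[Chapter~9]{BS}; in the symmetric case it is integration by parts) states that
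\[
 R\Re\mu\,\|v\|\le C\|\cL_\mu v\|\qquad\text{for }R\Re\mu\ge\gamma_0,
\]
with uniform $C$ and $\gamma_0$. Here $\Im\mu$ is removed by conjugation with $e^{i\tau\Im\mu}$, and the stationary version follows by inserting $\chi(\delta\tau)v$ and letting $\delta\to0$. For $R\Re\mu\le\gamma_0$, \eqref{hyp} is trivial.

For general $v$, use a partition of unity made of translates of one function of $s$. The commutators contribute $C\|v\|$. On $X$, add one chart for the region away from $Y$. Finally, \eqref{ell} gives $\|v\|_\mu\le C(\|\cL_\mu v\|+|\mu|\,\|tv\|+\|v\|)$. Multiplying by $\cos(\arg\mu)$ and using \eqref{hyp}, we get \eqref{both}.
\end{proof}

The next lemma is the exponential weight argument of \textsc{Combes--Thomas} \cite{CT}.

\begin{lemma}\label{exterior}
In the stationary case, for each $\eps$ there are $c,C>0$ such that, for $u\in\cD$ and $\Re\lambda\ge C$,
\[
 \|1_{t\ge\eps/2}\,u\|_H\le C\bigl(\|(A+\lambda)u\|_H+e^{-c\Re\lambda}\|u\|_H\bigr).
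\]
The same holds on $Y^\wedge$ for $t^{-1}P_0$ and $u\in W\oplus\omega\,\cE$.
\end{lemma}

\begin{proof}
Let $\gamma=\Re\lambda$ and $\varphi=1-\chi(4t/\eps)$. Apply \eqref{hyp} to $v=e^{c\gamma\varphi}(1-\chi(8t/\eps))u$. We have $t\ge\eps/8$ on $\supp v$, and $\varphi=0$ where $\chi(8t/\eps)$ varies. So, with $C$ depending on $\eps$ but not on $c$,
\[
 \gamma\|v\|_H\le C\bigl(e^{c\gamma}\|(A+\lambda)u\|_H+\|u\|_H+(c\gamma+1)\|v\|_H\bigr).
\]
For $c$ small and $\gamma$ large, the last term is absorbed. It remains to note that $v=e^{c\gamma}u$ for $t\ge\eps/2$.
\end{proof}

\subsection{The frozen operator}

\begin{lemma}\label{model}
For $\Re\mu>0$, the operator $P_0+\mu t\colon W\oplus\omega\,\cE\to L^2$ has finite-dimensional kernel and closed range. Suppose that no non-zero mode belongs to $W$. Then\textup{:}

\textup{(a)} Let $v\in W$, $\Phi\in\cE$, $|\nu|=1$, $|\arg\nu|\le\pi/4$, and $G=(P_0+t)(v+e^{-\nu t}\Phi)$. Then
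\[
 \|v\|_W\le C\bigl(\|G\|+|\Phi|\bigr),\qquad\dist(\Phi,\cK)\le C\|G\| .
\]

\textup{(b)} For $\Re\mu>0$ and $\Phi\in\cK$, the equation $(P_0+\mu t)U=0$ has a solution in $W\oplus\omega\,\cE$ with singular part $\kappa_\mu\Phi$.
\end{lemma}

\begin{proof}
Let $v\in W$ and $G=(P_0+\mu t)v$. By \eqref{both}, $\|v\|_W\le C(\|G\|+\|v\|)$. The part of $\|v\|$ in $t\ge R$ is at most $\|tv\|/R$. As there are no imaginary indicial roots, $P_0\colon H^1_F\to L^2$ is invertible \cite{Kon}. Applying this to $\chi(Rt)v$, we bound the part of $\|v\|$ in $t\le1/R$ by
\[
 C\bigl(\|G\|+\|v\|/R+\|1_{1/R\le t\le2/R}\,v\|\bigr).
\]
For large $R$ it follows that $\|v\|_W\le C(\|G\|+\|1_{1/R\le t\le R}\,v\|)$. The last term is compact and $\dim\cE<\infty$, which proves the first assertion.

(a) The operator $P_0+t$ is injective on $W$ with closed range, which gives the first inequality. The distance from $v+e^{-\nu t}\Phi$ to the space of modes is at most $C\|G\|$, and passing to singular parts gives the second.

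(b) Let $T(\mu)=P_0+\mu t$, and fix $\mu_0$. Let $S$ be a bounded left inverse of the restriction of $T(\mu_0)$ to a complement of its kernel. For $\mu$ near $\mu_0$, $\ker ST(\mu)$ is a graph over $\ker T(\mu_0)$ that depends holomorphically on $\mu$ and contains $\ker T(\mu)$. By dilation, $\dim\ker T(r\mu_0)$ is independent of $r>0$. So $T(\mu)$ vanishes on this graph for $\mu=r\mu_0$, and hence for all $\mu$ near $\mu_0$. The kernels therefore form a holomorphic bundle over $\Re\mu>0$. The same argument on $W$ shows that every $T(\mu)$ is injective there. Thus the singular parts of the kernels form a holomorphic family of subspaces of $\cE$. It equals $\kappa_\mu\cK$ for $\mu>0$, hence for all $\mu$.
\end{proof}

\section{Complex scaling with a variable angle}\label{sec3}

In this section and the next, $K\ge16$ is a large parameter and
\begin{equation}\label{range}
 \Re\lambda\ge1,\qquad|\lambda|\ge K^2,\qquad\theta=\arg\lambda .
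\end{equation}
\emph{Constants $C$ are independent of $K$, $\lambda$, $\eps$ and of the parameter $p$ below. Constants $C_K$ may depend on $K$.} We define
\begin{gather*}
 x(\sigma)=\arsinh(\sigma/K),\qquad m=Kx'=\frac1{\cosh x},\qquad\fm=m+\cos\theta,\\
 w(\sigma)=\exp\Bigl(\theta K\bigl(x(\sigma)-\arsinh(\sigma/|\lambda|^2)\bigr)\Bigr).
\end{gather*}
The multiplier $w(D)$ rotates $t$ through approximately the angle $\theta m(\sigma)$. The second term in the exponent only serves to keep $w$ bounded. The number $K(x(\sigma)-\arsinh(\sigma/|\lambda|^2))$ lies between $0$ and $\sigma$, and its modulus is at most $2K\log|\lambda|$ and at most $K\log(1+|\sigma|)$. Therefore
\begin{equation}\label{wbounds}
 |\lambda|^{-\pi K}\le w\le|\lambda|^{\pi K},\qquad w\le\max(1,e^{\theta\sigma}),\qquad w\le(1+|\sigma|)^{2K}.
\end{equation}
To freeze the angle we use the windows
\[
 g_p(\sigma)=\frac1{\cosh\bigl(\sqrt K\,(x(\sigma)-p)\bigr)},\qquad\psi_p=w\,g_p,\qquad p\in\R .
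\]

\begin{lemma}\label{weights}
The function $\psi_p$ is bounded and holomorphic near $0\le\Im\sigma\le1$. For real $\sigma$,
\begin{equation}\label{ratio}
 \psi_p(\sigma+i)=\psi_p(\sigma)\exp\bigl(i\theta m(\sigma)+O(K^{-1/2}\fm(\sigma))\bigr).
\end{equation}
For real $\sigma,\sigma'$ and $d=|\sigma-\sigma'|$,
\begin{equation}\label{temperate}
 |\psi_p(\sigma)-\psi_p(\sigma')|\le Cd\,(1+d)^{CK}(m\psi_p)(\sigma'),\qquad
 w(\sigma)\le(1+d)^{CK}w(\sigma').
\end{equation}
\end{lemma}

\begin{proof}
Near the strip, $|x'|\le2/K$ and $\sqrt K\,|\Im x|\le\pi/4$. So $\psi_p$ is bounded and holomorphic there, and $|\tanh(\sqrt K(x-p))|\le1$. We have
\[
 (\log\psi_p)'=\theta m-\theta m^*-K^{-1/2}\,m\tanh\bigl(\sqrt K(x-p)\bigr),\qquad
 m^*=\frac K{\sqrt{|\lambda|^4+\sigma^2}} .
\]
For $0\le r\le1$, $m(\sigma+ir)=m(\sigma)(1+O(1/K))$. By \eqref{range},
\[
 |m^*(\sigma+ir)|\le CK|\lambda|^{-2}\le CK^{-1}|\lambda|^{-1}\le CK^{-1}\cos\theta .
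\]
Integration from $\sigma$ to $\sigma+i$ gives \eqref{ratio}.

On the real axis $0\le m^*\le m$, so the logarithmic derivatives of $\psi_p$, $w$ and $m$ are bounded by $Cm\le CK/(1+|\sigma|)$. The integral of this bound over an interval of length $d$ is at most $CK\log(1+d)$. Together with $|\psi_p'|\le Cm\psi_p$, this proves \eqref{temperate}.
\end{proof}

For a function $v$ we define $n=n_v\ge0$ on $\R_\sigma$ by
\[
 n(\sigma)^2=(1+\sigma^2)\|\hat v(\sigma)\|^2+\|\nabla_y\hat v(\sigma)\|^2+|\lambda|^2\|\widehat{tv}(\sigma)\|^2,
\]
with norms taken in the remaining variables. By \eqref{shift} and \eqref{ratio},
\begin{equation}\label{equiv}
 C^{-1}\|\psi_pn\|\le\|\psi_p(D)v\|_\lambda\le C\|\psi_pn\|.
\end{equation}
In the time-dependent case, we call $v$ \emph{narrow} if its Fourier transform in $\tau$ is supported in $[-K^{-1/2}|\lambda|,K^{-1/2}|\lambda|]$. In the stationary case, every $v\in W$ is called narrow. The frozen angle and the rotated spectral parameter are given by
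\[
 m_p=1/\cosh p,\qquad\lambda_p=\lambda e^{-i\theta m_p}.
\]
Note that $\lambda_0=|\lambda|$.

\begin{lemma}\label{comm}
There is an $\eps(K)\in(0,K^{-1/2})$ such that, for $\eps\le\eps(K)$, $p\in\R$ and narrow $v$,
\[
 \bigl\|\cL_{\lambda_p}\psi_p(D)v-\psi_p(D)\cL_\lambda v\bigr\|\le CK^{-1/2}\,\|g_p^{1/2}\,\fm\,w\,n\|.
\]
\end{lemma}

\begin{proof}
By \eqref{shift}, the difference equals
\begin{multline*}
 [Q,\psi_p(D)]v+\bigl(\psi_p(D+i)-\psi_p(D)\bigr)(t\partial_\tau v)\\
 +\bigl(e^{-i\theta m_p}\psi_p(D+i)-\psi_p(D)\bigr)(\lambda tv).
\end{multline*}
For a term $cV$ of $Q$, $V$ commutes with $\psi_p(D)$. On the Fourier side, $[\psi_p(D),c]$ has the kernel
\[
 (2\pi)^{-1/2}\,\frac{\psi_p(\sigma)-\psi_p(\sigma')}{\sigma-\sigma'}\,\widehat{Dc}(\sigma-\sigma').
\]
By \eqref{coef} and \eqref{temperate}, it is bounded by $C_K\eps(1+|\sigma-\sigma'|)^{-2}(m\psi_p)(\sigma')$. Young's inequality bounds the first term by $C_K\eps\|m\psi_pn\|$. We choose $\eps(K)$ so that $C_K\eps(K)\le K^{-1/2}$.

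By \eqref{ratio}, $|\psi_p(\sigma+i)-\psi_p(\sigma)|\le C\fm\psi_p$. Since $v$ is narrow, the second term is at most $CK^{-1/2}\|\fm\psi_pn\|$.

Let $d=|x(\sigma)-p|$. As $\log\cosh$ has Lipschitz constant $1$, we have $|m-m_p|\le m(e^d-1)$. So, by \eqref{ratio}, the symbol in the third term is bounded by $C(e^d-1+K^{-1/2})\fm\psi_p$. The lemma now follows from $g_p\le1$ and
\[
 (e^d-1)\,g_p^{1/2}\le\sqrt2\,d\,e^{d-\sqrt Kd/2}\le CK^{-1/2}.\qedhere
\]
\end{proof}

\section{The estimate at the vertex}\label{sec4}

We keep the notation of Section~\ref{sec3} and put
\[
 \cN(v)=\|\fm\,w\,n_v\| .
\]
This is finite, because $w$ is bounded. The next proposition uses only Lemma~\ref{classical} and \eqref{coef}. It reduces the problem to the operator $P_0+|\lambda|t$.

\begin{proposition}\label{key}
For $K$ large, $\eps\le\eps(K)$ and narrow $v$,
\begin{gather}
 \cN(v)\le C\bigl(\|w(D)\cL_\lambda v\|+\|\psi_0(D)v\|\bigr),\label{key1}\\
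 \bigl\|(P_0+|\lambda|t)\psi_0(D)v-\psi_0(D)\cL_\lambda v\bigr\|\le CK^{-1/2}\cN(v).\label{key2}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{Step 1.}\enspace We have $\arg\lambda_p=\theta(1-m_p)$. Hence $\cos(\arg\lambda_p)$ is at least $\cos\theta$, and at least $\sin(\pi m_p/2)\ge m_p$. Apply \eqref{both} with $\mu=\lambda_p$ to $\psi_p(D)v$. By \eqref{equiv} and Lemma~\ref{comm},
\[
 (m_p+\cos\theta)\|g_pwn\|\le C\bigl(\|g_pw\,\widehat{\cL_\lambda v}\|+\|g_pw\hat v\|+K^{-1/2}\|g_p^{1/2}\fm wn\|\bigr).
\]
Square this and integrate over $p\in\R$. For each $\sigma$,
\[
 \int g_p^2\,dp\le\int g_p\,dp=\frac\pi{\sqrt K},\qquad
 \int(m_p+\cos\theta)^2g_p^2\,dp\ge\frac{\fm^2}{C\sqrt K},
\]
where the last bound comes from the interval $|p-x(\sigma)|\le K^{-1/2}$. Thus
\begin{equation}\label{step1}
 \cN(v)\le C_1\bigl(\|w(D)\cL_\lambda v\|+\|w\hat v\|+K^{-1/2}\cN(v)\bigr),
\end{equation}
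with $C_1$ independent of $K$.

\textbf{Step 2.}\enspace Let $R=8C_1$ and $K\ge\max(16,R^2)$. The function $|\sigma|m(\sigma)$ increases with $|\sigma|$ and is at least $R/2$ at $|\sigma|=R$. So the part of $\|w\hat v\|$ in $|\sigma|\ge R$ is at most $2\cN(v)/R$. For $|\sigma|\le R$ we have $\sqrt K|x|\le1$, so $w\le2\psi_0$. Inserting these bounds into \eqref{step1} and absorbing, we obtain \eqref{key1}.

\textbf{Step 3.}\enspace We have $\cL_{\lambda_0}=P_0+|\lambda|t+Q+t\partial_\tau$. By \eqref{coef}, \eqref{equiv} and narrowness,
\[
 \|(Q+t\partial_\tau)\psi_0(D)v\|\le CK^{-1/2}\|g_0wn\|.
\]
Since $\cosh(\sqrt Kx)\ge\cosh2x\ge\cosh^2x$, we have $g_0\le g_0^{1/2}\le m\le1$. So \eqref{key2} follows from Lemma~\ref{comm} with $p=0$.
\end{proof}

\emph{For the rest of this section, assume that no non-zero mode belongs to $W$.} Lemma~\ref{model}\,(a) with $\Phi=0$, in the variable $|\lambda|t$, gives $\|\psi_0(D)v\|\le C\|(P_0+|\lambda|t)\psi_0(D)v\|$. Combining this with \eqref{key1} and \eqref{key2}, we get:

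\begin{corollary}\label{regular}
For $K$ large, $\eps\le\eps(K)$ and narrow $v$, we have $\cN(v)\le C\|w(D)\cL_\lambda v\|$.
\end{corollary}

We now admit singular parts.

\begin{proposition}\label{singular}
In the stationary case, for each $\delta>0$ there are $\eps_0$, $R$ and $M$ with the following property. Let $\eps\le\eps_0$, $\Re\lambda\ge1$ and $|\lambda|\ge R$. Let $u\in W\oplus\omega\,\cE$ have singular part $\kappa_\lambda\Phi$, and put $f=\cL_\lambda u$. Then
\begin{align}
 \|tu\|&\le|\lambda|^M\bigl(\|f\|+|\Phi|\bigr),\label{sing1}\\
 \dist(\Phi,\cK)&\le|\lambda|^M\|f\|+\delta|\Phi|.\label{sing2}
\end{align}
\end{proposition}

\begin{proof}
We write $o(1)$ for a quantity that becomes arbitrarily small if first $K$ and then $|\lambda|$ are taken large, uniformly in $\theta$ and in $\eps\le\eps(K)$.

\textbf{Step 1.}\enspace Put $\rho=|\lambda|t$ and $\nu=e^{i\theta/2}$, and suppress the variable $y$. Write
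\[
 u=v+h,\qquad h=e^{-\nu\rho}\,\Phi(e^{i\theta}\rho).
\]
Then $v\in W$, because the exponents in $\Phi$ have real part greater than $-1$. Let $a_0$ be the coefficient of $t\partial_t$ in $P_0$. Since $P_0\Phi=0$,
\[
 \cL_\lambda v=f-q-Qh,\qquad q:=(P_0+\lambda t)h=(e^{i\theta}-\nu a_0)\,\rho h .
\]
The coefficients of $Q$ and their $s$--derivatives are $O(\rho/|\lambda|)$. So $\|\partial_s^jQh\|\le C_j|\Phi|/|\lambda|$ for all $j$, and \eqref{wbounds} gives
\[
 \|w(D)Qh\|\le C_K|\Phi|/|\lambda|=o(1)|\Phi|.
\]

\textbf{Step 2.}\enspace The function $q$ is holomorphic in $\log\rho$. For $|\theta'-\theta/2|\le3\pi/8$, the function $q(e^{-i\theta'}\rho)$ decays like a positive power of $\rho$ at $0$ and exponentially at infinity. By Cauchy's theorem, its Fourier transform is $e^{\theta'\sigma}\hat q$. This range of $\theta'$ contains the $\pi/8$--neighborhoods of $0$ and $\theta$. Hence
\[
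 \bigl\|e^{\pi|\sigma|/8}\max(1,e^{\theta\sigma})\,\hat q\bigr\|\le C|\Phi|,\qquad
 e^{\theta D}q=(P_0+\rho)\bigl(e^{-\bar\nu\rho}\Phi(\rho)\bigr).
\]
As $K\to\infty$, $\psi_0(\sigma)\to e^{\theta\sigma}$ locally uniformly in $\sigma$, and uniformly in $\lambda$ subject to \eqref{range}. With \eqref{wbounds}, we conclude that
\[
 \|w(D)q\|\le C|\Phi|,\qquad\bigl\|\bigl(e^{\theta D}-\psi_0(D)\bigr)q\bigr\|=o(1)|\Phi|.
\]

\textbf{Step 3.}\enspace Let $G=(P_0+\rho)\bigl(\psi_0(D)v+e^{-\bar\nu\rho}\Phi(\rho)\bigr)$. Then
\begin{multline*}
 G=\bigl((P_0+\rho)\psi_0(D)v-\psi_0(D)\cL_\lambda v\bigr)\\
 +\psi_0(D)(f-Qh)+\bigl(e^{\theta D}-\psi_0(D)\bigr)q,
\end{multline*}
so \eqref{key2} gives
\[
 \|G\|\le CK^{-1/2}\cN(v)+\|w(D)f\|+o(1)|\Phi|.
\]
By Lemma~\ref{model}\,(a) in the variable $\rho$,
\[
 \|\psi_0(D)v\|\le C\bigl(\|G\|+|\Phi|\bigr),\qquad\dist(\Phi,\cK)\le C\|G\|.
\]
The first inequality and \eqref{key1} yield $\cN(v)\le C(\|w(D)f\|+|\Phi|)$ for large $K$. The second then yields $\dist(\Phi,\cK)\le C\|w(D)f\|+o(1)|\Phi|$. We fix $K$ and $R$ so that this $o(1)$ is at most $\delta$.

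Finally, $\|w(D)f\|\le|\lambda|^{\pi K}\|f\|$ and $\|th\|\le C|\Phi|$. Also $\|tv\|\le|\lambda|^{\pi K}\cN(v)$, since $|\lambda|\fm\ge\Re\lambda\ge1$. This proves \eqref{sing1} and \eqref{sing2}.
\end{proof}

\section{The Lopatinskii condition at the vertices}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{chaz}, well-posedness is equivalent to a polynomial bound for $(A+\lambda)^{-1}\colon H\to\cD$ on a logarithmic region, and such a bound gives the linear growth of $N$. Below, $\lambda$ ranges over a logarithmic region that we shrink as needed, and the exponent $M$ may increase from line to line.

\textbf{Step 1.}\enspace Assume the conditions in (a) or in (b). We claim that, for small $\eps$,
\begin{equation}\label{near}
 \|u\|_H\le|\lambda|^M\|(A+\lambda)u\|_H\qquad\text{for $u\in\cD$ supported in $t\le\eps$.}
\end{equation}
Regard $u$ as a function on $Y^\wedge$. Then $f=\cL_\lambda u$ has norm $\|(A+\lambda)u\|_H$. The singular part of $u$ is $\kappa_\lambda\Phi$ with $\Phi\in\kappa_\lambda^{-1}\cS$, so $\Delta(\lambda)|\Phi|\le\dist(\Phi,\cK)$. By \eqref{sing1}, it suffices to show that $|\Phi|\le|\lambda|^M\|f\|$.

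In case (a), this follows from \eqref{sing2} with $\delta=\frac12\inf\Delta$.

In case (b), take $\delta=1/2$, and $\eps$ so small that $P^\eps=P_0$. Write $\Phi=\Phi'+\Phi''$ with $\Phi'\in\cK$ and $\Phi''\perp\cK$. By Lemma~\ref{model}\,(b), $\cL_\lambda U=0$ has a solution with singular part $\kappa_\lambda\Phi'$. Applying \eqref{sing2} to $u-U$, we get
\[
 \Delta(\lambda)|\Phi|\le|\Phi''|\le2|\lambda|^M\|f\|,
\]
and the lower bound on $\Delta$ proves the claim.

\textbf{Step 2.}\enspace Let $u\in\cD$ be arbitrary. Apply \eqref{near} to $\chi(2t/\eps)u$. The commutator term and $(1-\chi(2t/\eps))u$ are supported in $t\ge\eps/2$, so Lemma~\ref{exterior} gives
\[
 \|u\|_H\le|\lambda|^M\bigl(\|(A+\lambda)u\|_H+e^{-c\Re\lambda}\|u\|_H\bigr).
\]
On a smaller logarithmic region the last term is absorbed. The norm of $\cD$ is equivalent to the graph norm, so $\|u\|_\cD\le|\lambda|^M\|(A+\lambda)u\|_H$. By (i) and the compactness of $\cD\subset H$, $A+\lambda$ has index zero and is therefore invertible. This proves (a) and the sufficiency in (b).

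\textbf{Step 3.}\enspace Conversely, let $P=P_0$ near $Y$, and suppose that $A+\lambda$ is invertible with
\begin{equation}\label{res}
 \|u\|_\cD\le|\lambda|^M\|(A+\lambda)u\|_H .
\end{equation}
Then (i) holds. Fix a small $\eps$. If $U\in W$ is a non-zero mode, put $u=\chi(2t/\eps)U(\lambda t,y)$ for large $\lambda>0$. Lemma~\ref{exterior} on $Y^\wedge$ gives $\|(A+\lambda)u\|_H\le Ce^{-c\lambda}\|u\|_H$, which contradicts \eqref{res}. So (ii) holds.

If $\cS\ne0$, choose $\Phi\in\kappa_\lambda^{-1}\cS$ with $|\Phi|=1$ and $\dist(\Phi,\cK)=\Delta(\lambda)$. Define $\Phi'$, $\Phi''$ and $U$ as in Step~1. By \eqref{sing1}, $\|tU\|\le|\lambda|^M$. The function $u=\chi(2t/\eps)(U+\kappa_\lambda\Phi'')$ has singular part $\kappa_\lambda\Phi$, so it belongs to $\cD$. The norms of $\kappa_\lambda^{\pm1}$ are $O(|\lambda|)$. Hence $\|u\|_\cD\ge(C|\lambda|)^{-1}$, while Lemma~\ref{exterior} gives
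\[
 \|(A+\lambda)u\|_H\le|\lambda|^M\bigl(\Delta(\lambda)+e^{-c\Re\lambda}\bigr).
\]
By \eqref{res}, $\Delta(\lambda)+e^{-c\Re\lambda}\ge|\lambda|^{-M}$. On a smaller logarithmic region, this is the required bound for $\Delta$.
\end{proof}

\section{Time-dependent coefficients}\label{sec6}

We assume the hypotheses of Theorem~\ref{main2}. Fix $\tau_0$, and fix $K$ and $\eps$ as in Corollary~\ref{regular}. From now on, constants may depend on $K$ and $\eps$. For real $\gamma\ge K^2$, let $\Gamma$ be the Fourier multiplier in $\tau$ with symbol $|\gamma+i\xi|$. Let $M$ be an integer with $M\ge\pi K+1$.

\begin{proposition}\label{timeest}
Let $r\in\Z$, and let $\beta(\tau,s,y)$ be an endomorphism of $E$ that is bounded together with all its derivatives in $\tau$ and $s$. There are $C$ and $\gamma_0$ such that, for $\gamma\ge\gamma_0$ and $v\in H^{r+M+1}(\R;W)$,
\begin{equation}\label{time}
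 \|\Gamma^{r-M}v\|_W\le C\,\|\Gamma^{r+M}(\cL_\gamma+t\beta)v\|.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.}\enspace Choose $\varphi\in C_c^\infty(-1,1)$ with $\sum_{j\in\Z}\varphi(\cdot-j)=1$. For a small $\eta>0$, depending only on $K$, put
\[
 \varphi_j(\xi)=\varphi\bigl(\eta^{-1}\arsinh(\xi/\gamma)-j\bigr),\qquad\xi_j=\gamma\sinh(j\eta),\qquad\mu_j=\gamma+i\xi_j .
\]
Thus $|\mu_j|=\gamma\cosh(j\eta)$, and $|\xi-\xi_j|\le2\eta|\mu_j|$ on $\supp\varphi_j$. We also write $\varphi_j$ for the corresponding Fourier multiplier in $\tau$, and set $v_j=\varphi_jv$. If $2\eta\le K^{-1/2}$, then $e^{-i\xi_j\tau}v_j$ is narrow for $\lambda=\mu_j$. Let $w_j$ and $n_j$ be the functions $w$ and $n_{v_j}$ for this $\lambda$, and put $z_j=\|w_jn_j\|/|\mu_j|$. Since $\fm\ge\gamma/|\mu_j|$, Corollary~\ref{regular} gives
\begin{equation}\label{block}
 \gamma z_j\le C\|w_j(D)\cL_\gamma v_j\|.
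\end{equation}
With $f=(\cL_\gamma+t\beta)v$, we have
\[
 \cL_\gamma v_j=\varphi_jf+\sum_kB_jv_k,\qquad B_j=[Q,\varphi_j]-\varphi_j\,\beta t .
\]

\textbf{Step 2.}\enspace Multiplication by a function of $s$ with bounded derivatives of all orders is bounded for the norm $\|w_j(D)\cdot\|$, uniformly in $j$. Indeed, its block between two unit intervals in $\sigma$ at distance $d$ has norm $O((1+d)^{-l})$ for every $l$, and \eqref{temperate} applies. Hence $\beta$ and the coefficients $c$ of $Q$ are functions of $\tau$ with values in the bounded operators for this norm, and all their derivatives are bounded uniformly in $j$.

The convolution kernel of $\varphi_j$ has first absolute moment $O(1/|\mu_j|)$, so $[c,\varphi_j]$ has norm $O(1/|\mu_j|)$. By the definition of $n_k$, it follows that
\[
 \|w_j(D)B_jv_k\|\le C\,z_k\sup_\sigma(w_j/w_k)\qquad\text{for }|j-k|\le2 .
\]
For such $j,k$, we have $\bigl|\log|\mu_j/\mu_k|\bigr|\le2\eta$ and $|\arg\mu_j-\arg\mu_k|\le4\eta\gamma/|\mu_j|$. Therefore
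\[
 \log(w_j/w_k)\le C+8K\eta\,\frac\gamma{|\mu_j|}\log|\mu_j|\le C+8K\eta\log\gamma .
\]
We take $\eta\le1/(16K)$, so that $w_j/w_k\le C\gamma^{1/2}$.

For $|j-k|\ge3$, the supports of $\varphi_j$ and $\varphi_k$ are at distance at least $C^{-1}\max(|\mu_j|,|\mu_k|)$. Only time frequencies of $c$ and $\beta$ of at least this size contribute to $B_jv_k$. By smoothness in $\tau$ and \eqref{wbounds}, for every $l$,
\[
 \|w_j(D)B_jv_k\|\le C_l\,|\mu_j\mu_k|^{-l}z_k .
\]

\textbf{Step 3.}\enspace Multiply \eqref{block} by $|\mu_j|^r$ and take the norm in $\ell^2(\Z)$. The number $S=\|(|\mu_j|^rz_j)_j\|_{\ell^2}$ is finite by the assumption on $v$. Step~2 and \eqref{wbounds} give
\[
 \gamma S\le C\|\Gamma^{r+M}f\|+C\gamma^{1/2}S .
\]
For large $\gamma$ the last term is absorbed. As $\|v_j\|_W\le C|\mu_j|^Mz_j$, \eqref{time} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We follow the usual duality method, as in \cite[Chapter~7]{CP}.

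\textbf{Step 1: existence on the cone.}\enspace The formal adjoint of $\cL_\gamma$ is $(P^\eps)^*+t(-\partial_\tau+\gamma)$. With the adjoint boundary condition, and after reversing time, it again satisfies (E) and (H), see \cite{BS,CP}. We make the adjoint boundary condition independent of $(\tau,t)$ by a bundle automorphism which is a smooth function of $y$ and of the point used to define $P^\eps$, and which is the identity at $(\tau_0,0)$. The resulting operator differs from $P_0^*$ by an operator with the properties listed in and after \eqref{coef}. There are no imaginary indicial roots of $P_0^*$, and $P_0^*+t$ is injective on its space $W$ because $P_0+t$ is onto. So we may choose $K$ and $\eps$ such that Proposition~\ref{timeest} holds for the adjoint as well.

Let $r\ge M+2$, and let $\gamma$ be large. By the Hahn--Banach theorem, the boundary problem $(\cL_\gamma+t\beta)v=f$ then has a weak solution $v\in H^r(\R;L^2)$ for each $f\in C_c^\infty(\R;L^2)$. Now $(1+t)\cL_\gamma(1+t)^{-1}$ has the form $\cL_\gamma+t\beta$. So, if $f$ is supported in $t\le1$, we can solve $\cL_\gamma v=f$ with $(1+t)v\in H^r(\R;L^2)$. Then $P^\eps v\in H^{r-1}(\R;L^2)$, and elliptic regularity with \eqref{ell} gives $v\in H^{r-1}(\R;W)$. Applying this to $e^{-\gamma\tau}f$, we obtain solutions $u_\gamma\in e^{\gamma\tau}H^{r-1}(\R;W)$ of $\cL_0u=f$.

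\textbf{Step 2: causality.}\enspace The function $e^{-\gamma\tau}(1+e^\tau)^{-1}(u_\gamma-u_{\gamma+1})$ lies in $H^{r-1}(\R;W)$. It is annihilated by $\cL_\gamma+t\beta$ with $\beta=e^\tau/(1+e^\tau)$, so it vanishes by \eqref{time}. Thus $u=u_\gamma$ is the same for all large integers $\gamma$. By \eqref{time} it is also independent of $r$, so $u\in C^\infty(\R;W)$. If $f=0$ for $\tau\le\tau_1$, then \eqref{time} with $r=M$ gives
\[
 \|e^{-\gamma(\tau-\tau_1)}u\|_W=O(\gamma^{2M})\qquad\text{as }\gamma\to\infty,
\]
so $u=0$ for $\tau\le\tau_1$. The same argument shows that any $u\in C_c^\infty(\R;W)$ vanishes for $\tau\le\tau_1$ if $\cL_0u$ does.

\textbf{Step 3: gluing.}\enspace Away from the vertices, the classical theory provides local existence, uniqueness and finite speed of propagation \cite{BS,CP}. By (E), spatial derivatives are controlled by time derivatives. So data that are smooth in $\tau$ with values in $L^2$ give solutions that are smooth in $\tau$ with values in $H^1_F$.

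Let $I$ be a short interval around $\tau_0$, and let $f\in C^\infty(\R;H)$ vanish for $\tau\le\tau_1$, where $\tau_1\in I$. We cut $f$ off beyond $I$. Solve $\cL_0u_1=t\chi(4t/\eps)f$ on the cone by Steps~1 and~2. If $I$ is short enough, then $u_1=0$ for $t\ge\eps$ and $\tau\in I$. Likewise, $Lu_2=(1-\chi(4t/\eps))f$ has a classical solution on $I$ that vanishes for $t\le\eps/8$ and for $\tau\le\tau_1$. Then $u_1+u_2$ solves \eqref{prob} on $I$. A solution of $Lu=0$ on $I$ that vanishes for $\tau\le\tau_1$ vanishes for $t\ge\eps/2$ by finite speed, and then everywhere by Step~2, after a cut-off in time.

Finitely many such intervals cover any compact time interval, which gives global uniqueness. To continue a solution $u$ from one interval into the next, choose a function $\vartheta(\tau)$ that drops from $1$ to $0$ inside their overlap, and add to $\vartheta u$ the solution with right-hand side $f-L(\vartheta u)$. This gives global existence.
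\end{proof}

\section{Examples}\label{sec7}

The first example shows that the loss of derivatives can grow with time. The second is a constant coefficient problem in a polygon to which the energy method does not apply.

\subsection{First example}\label{ex1}

On $X=[0,1]$, with vertex $t=0$, consider
\[
 A=\begin{pmatrix}1&0\\0&-1\end{pmatrix}\partial_t-\frac\alpha t\begin{pmatrix}1&1\\1&1\end{pmatrix},\qquad u_+(1)+u_-(1)=0,\qquad\alpha>0 .
\]
This is the first-order form of $\phi_{\tau\tau}-2\alpha t^{-1}\phi_\tau=\phi_{tt}$, with $u_\pm=\phi_\tau\mp\phi_t$. We work in $L^2(dt)$, which becomes $H$ after conjugation with $t^{1/2}$. Before this conjugation, the only indicial root is $0$, with a Jordan block of size two, so $\dim\cE=2$. Let $\cS$ be spanned by the constant vector $(1,-1)$. The maximal operator is onto and has a one-dimensional kernel, so $A\colon\cD\to H$ has index zero.

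For $\lambda\ne0$, the solutions of $(A+\lambda)u=0$ with singular part in $\cS$ are the multiples of
\[
 u_\pm=\lambda\phi\mp\phi',\qquad\phi=te^{-\lambda t}\,{}_1F_1(1-\alpha;2;2\lambda t).
\]
For $\lambda=1$, this grows exponentially unless $\alpha$ is an integer, in which case it decays. By Theorem~\ref{main}\,(b), the problem is well posed if and only if $\alpha\notin\Z$.

For $\alpha\notin\Z$, the function ${}_1F_1(1-\alpha;2;2\lambda)$ has infinitely many zeros, and they satisfy $\Re\lambda=\alpha\log|\lambda|+O(1)$, see \cite[\S13.9(i)]{DLMF}. Each gives an eigenfunction $u\in\cD$, so $-A$ does not generate a strongly continuous semigroup. Let $\vartheta(\tau)$ rise from $0$ to $1$ on $[0,1]$. Inserting $\vartheta e^{\lambda\tau}u$ into \eqref{loss} with $\tau_0=0$, we find that $N\ge\alpha(T-1)$.

\subsection{Second example}

In a polygon with an even number of sides, consider two copies of the $2\times2$ wave system,
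\[
 A(u_1,u_2)=\bigl((\partial_{x_1}-i\partial_{x_2})u_2,\ (\partial_{x_1}+i\partial_{x_2})u_1\bigr),\qquad u_1,u_2\in\C^2 .
\]
Regard the outer normal $\mathbf n$ as a complex number and put $u^\pm=u_1\pm\bar{\mathbf n}u_2$. The outgoing energy flux is proportional to $|u^+|^2-|u^-|^2$. On consecutive sides, impose alternately $u^-=R_1u^+$ and $u^-=R_2u^+$, where
\[
 R_1=\begin{pmatrix}0&\zeta\\0&0\end{pmatrix},\qquad R_2=\begin{pmatrix}0&0\\\zeta&0\end{pmatrix},\qquad\zeta\in\C .
\]
Each $R_j$ is a strict contraction for some metric on $\C^2$. So the uniform Kreiss--Lopatinskii condition holds on each side, and (E) and (H) are satisfied. For $|\zeta|>1$, no constant symmetrizer makes both conditions dissipative, because $R_1R_2$ has the eigenvalue $\zeta^2$.

The boundary conditions can be written as $\bar{\mathbf n}u_2=(1-2R_j)u_1$. At a corner of angle $\alpha$, insert $u_1=(x_1+ix_2)^zc_1$ and $u_2=(x_1-ix_2)^zc_2$. One finds that $z$ is an indicial root exactly when $-e^{-i(2z+1)\alpha}$ is an eigenvalue of $(1+2R_1)(1-2R_2)$. This matrix has determinant $1$ and trace $2-4\zeta^2$. So the line $\Re z=-1/2$ is free of roots if and only if $\zeta$ lies in the connected set
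\[
 \Omega=\C\setminus\bigl((-\infty,-1]\cup[1,\infty)\bigr).
\]
We conjugate with $t^{1/2}$, which moves this line to the imaginary axis.

For $\zeta=0$, the conjugated operator $P_0$ and its adjoint are accretive on $L^2$, so $P_0+t$ is bijective. Let $\chi_1(y)$ and $\chi_2(y)$ have disjoint supports and equal $1$ on the respective sides. The substitution $u_2=(1-2\chi_1R_1-2\chi_2R_2)u_2'$ makes the boundary conditions independent of $\zeta$. By Lemma~\ref{model}, $P_0+t\colon W\to L^2$ is then a holomorphic family of semi-Fredholm operators over $\Omega$. It is therefore bijective outside a discrete subset of $\Omega$. For every other $\zeta\in\Omega$, however large, Theorem~\ref{main2} shows that the problem is well posed, with $u$ in $t^{-1/2}H^1_F$ and $f$ in $t^{-1/2}H$.

\appendix
\section{Logarithmic regions}\label{appA}

The following is a form of a theorem of \textsc{Chazarain} \cite{Cha}. We include a proof adapted to our definition.

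\begin{lemma}\label{chaz}
Let $A$ be independent of $\tau$. Problem \eqref{prob} is well posed in $\cD$ if and only if there are $C$ and $M$ such that, for $\lambda\in\Lambda_C$, $A+\lambda\colon\cD\to H$ has an inverse of norm at most $|\lambda|^M$. In this case \eqref{loss} holds for any $N\ge M+2+C(T-\tau_0)$.
\end{lemma}

\begin{proof}
We may take $\tau_0=0$. Assume the resolvent bound. For $f$ with compact support in $[0,\infty)$, set
\[
 u(\tau)=\frac1{2\pi i}\int_{\partial\Lambda_C}e^{\lambda\tau}(A+\lambda)^{-1}\tilde f(\lambda)\,d\lambda,\qquad\tilde f(\lambda)=\int e^{-\lambda\tau}f(\tau)\,d\tau .
\]
On the contour, $|e^{\lambda\tau}|=(2+|\lambda|)^{C\tau}$ and $\|\tilde f(\lambda)\|_H\le|\lambda|^{-N}\int\|\partial_\tau^Nf\|_H\,d\tau$. So $u$ is smooth and $Lu=f$. Closing the contour to the right shows that $u=0$ for $\tau<\inf\supp f$. A partition of unity in $\tau$ now gives existence for general $f$. Since $f$ may be modified for $\tau>T$, we also get \eqref{loss}.

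For uniqueness, let $Lu=0$ with $u=0$ for $\tau\le0$. Take $\vartheta(\tau)$ equal to $1$ for $\tau\le T$ and to $0$ for large $\tau$. By the Laplace transform, $\vartheta u$ is given by the formula above with $f=\vartheta'u$. Hence it vanishes for $\tau<T$.

Conversely, assume well-posedness. Let $\vartheta$ now rise from $0$ to $1$ on $[0,1]$, and let $\Re\lambda\ge1$. For $v\in\cD$, estimate \eqref{loss} with $T=2$, applied to $\vartheta e^{\lambda\tau}v$, gives
\[
 \|v\|_\cD\le C|\lambda|^N\bigl(\|(A+\lambda)v\|_H+e^{-\Re\lambda}\|v\|_H\bigr).
\]
For $g\in H$, solve $Lu=\vartheta'e^{\lambda\tau}g$ and put $v=\int_0^2e^{-\lambda\tau}u\,d\tau$. Then
\[
 (A+\lambda)v=g-e^{-2\lambda}u(2),\qquad\|e^{-2\lambda}u(2)\|_H\le C|\lambda|^Ne^{-\Re\lambda}\|g\|_H .
\]
On a suitable logarithmic region both error terms are small. So $A+\lambda$ is bijective there, with a polynomially bounded inverse.
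\end{proof}

\end{document}
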